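\documentclass[10pt]{amsart}
\usepackage{amssymb,amsthm,amsmath,mathtools}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}

\title[Regularity of quasistatic crack paths in planar elasticity]{Regularity of quasistatic crack paths in planar linear elasticity under a connectedness constraint}
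\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider Francfort--Marigo quasistatic evolutions in planar isotropic elasticity, within the class of connected cracks. We prove that the crack is a Lipschitz curve near each of its new interior points, with the exception of a closed countable set. Moreover, the crack has a tangent at every tip that it creates, and the stress blows up there to the critical opening mode. Griffith's criterion and the principle of local symmetry thus hold at every tip, although the path is only assumed to be connected and of finite length.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In the theory of brittle fracture of Francfort and Marigo \cite{FM}, a crack grows so as to minimize at each time the sum of the elastic energy and of its length, among the cracks which contain the earlier ones. The path is an unknown of the problem. In the classical theory going back to Griffith, it is instead a curve, either prescribed or steered by an additional postulate. The price of the variational approach is that its existence theorems only produce a set of finite length. We show in this paper that this set is made of curves and obeys the classical laws, in the model of planar linear elasticity with connected cracks.

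Let us describe the model. Let $\Omega\subset\R^2$ be a bounded Lipschitz domain with connected boundary, and let $\partial_N\Omega$ be a closed subset of $\partial\Omega$ with finitely many components. Let $\A\xi=\lambda(\operatorname{tr}\xi)I+2\mu\xi$, with $\mu>0$ and $\lambda+\mu>0$. A \emph{crack} is a compact connected set $K\subset\overline\Omega$ with $0<\HH^1(K)<\infty$. For $g\in H^1(\R^2;\R^2)$, its Griffith energy is
\[
\EE(g,K)=\min_u\int_{\Omega\setminus K}\A e(u):e(u)\dd x+\HH^1(K),
\]
where $e(u)$ is the symmetrized gradient and $u\in H^1_{\rm loc}(\R^2\setminus(K\cup\partial_N\Omega);\R^2)$ is equal to $g$ outside $\overline\Omega$. The \emph{stress} of $(g,K)$ is $\sigma=\A e(u)$, for a minimizer $u$.

\begin{definition}\label{def_evolution}
Let $g\in W^{1,1}(0,T;H^1(\R^2;\R^2))$. A \emph{quasistatic evolution} is a nondecreasing family of cracks $(K(t))_{0\le t\le T}$ such that for all $t$,
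\begin{gather}
\EE(g(t),K(t))\le\EE(g(t),L)\quad\text{for every crack }L\supset K(t),\label{eq_stability}\\
\EE(g(t),K(t))=\EE(g(0),K(0))+2\int_0^t\!\!\int_\Omega\sigma(s):e(\dot g(s))\dd x\dd s,\label{eq_balance}
\end{gather}
where $\sigma(s)$ is the stress of $(g(s),K(s))$.
\end{definition}

Such evolutions were constructed by Chambolle \cite{Ch}, after the antiplane case had been treated by Dal Maso and Toader \cite{DT}. Weak formulations without topological constraint were solved in \cite{FL,FS}.

The regularity theory has so far dealt mostly with the static problem. For the scalar Mumford--Shah functional, connected minimizers were described by Bonnet \cite{Bo}, and the planar conjecture has now been settled \cite{De,OA}. For the Griffith functional, partial regularity was proved for connected planar cracks in \cite{BIL}, and for all planar almost-minimizers in \cite{FLS1,FLS2}. Labourie and Lemenant \cite{LL} obtained an $\eps$-regularity theorem in any dimension under a separating condition. Very recently, Labourie, Lemenant and Nahon \cite{LLN} found a monotonicity formula for the Airy function and deduced that a connected planar minimizer consists of $C^1$ arcs, triple junctions and tips.

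All these results use competitors which remove a part of the crack, and \eqref{eq_stability} does not allow them. By itself, \eqref{eq_stability} implies no regularity, since every crack satisfies it when $g=0$. The evolving crack is known to be closed in the planar antiplane weak formulation \cite{BG}. In elasticity, energy release rates and kinking have been studied under assumptions on the shape of the crack near its tip \cite{CFM,BCL}; see also \cite{LLN}. We know of no result in the literature which derives the regularity of the path from the evolution law in linear elasticity.

We say that a set is \emph{regular} at a point if, near this point and in suitable orthonormal coordinates, it is the graph of a $\frac1{10}$-Lipschitz function whose left derivative exists everywhere and is left-continuous. Such a derivative has at most countably many discontinuities. Our main result is the following.

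\begin{theorem}\label{thm_main}
Let $(K(t))$ be any quasistatic evolution. There is an at most countable set $\Sigma$, relatively closed in $\Omega\setminus K(0)$, such that $K(T)$ is regular at every point of $(K(T)\cap\Omega)\setminus(K(0)\cup\Sigma)$.
\end{theorem}

Our second result describes the growth and has no exceptional set. Let $K(t-)$ be the closure of $\bigcup_{s<t}K(s)$ and let $K(t+)=\bigcap_{s>t}K(s)$, with $K(0-)=K(0)$ and $K(T+)=K(T)$. We say that $x\in\Omega$ is a \emph{tip created at time $t$} in the two following cases.
\begin{itemize}
\item \emph{First kind:} $x\in K(t-)$, $t>0$, and $x\notin K(s)$ for all $s<t$. We set $K^x=K(t-)$.
\item \emph{Second kind:} $x\in K(t+)\setminus K(t-)$ and $K(t+)\setminus\{x\}$ is connected. We set $K^x=K(t+)$.
\end{itemize}
Every point of $(K(T)\cap\Omega)\setminus K(0)$ either is a tip of the first kind or belongs to a \emph{jump} $K(t+)\setminus K(t-)$.

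\begin{theorem}\label{thm_tips}
Let $(K(t))$ be any quasistatic evolution.
\begin{enumerate}[label=\roman*)]
\item Let $x$ be a tip created at time $t$ and let $\sigma$ be the stress of $(g(t),K^x)$. As $r\to0$, the sets $(K^x-x)/r$ converge to a half-line, and $r^{1/2}\sigma(x+r\,\cdot)$ converges in $L^2_{\rm loc}(\R^2)$ to a pure opening mode of this half-line (of either sign) with energy release rate $1$.
\item For every $t\in(0,T]$ and every compact set $Q\subset\Omega$, there is $s<t$ such that $Q\cap K(t-)\setminus K(s+)$ is covered by finitely many Lipschitz arcs contained in $K(t-)$. The points of each arc are created in monotone order.
\end{enumerate}
\end{theorem}

The first item contains Griffith's criterion and the principle of local symmetry of Goldstein and Salganik \cite{GS}. The results are interior ones, and they use the dimension, the isotropy and the connectedness of the cracks. We do not obtain the corresponding statement for the unconstrained evolutions of \cite{FS}. We do not know whether $\Sigma$ is locally finite; the difficulty is the restart of an old tip under a mixed-mode load.

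Here is the outline of the proof. The monotonicity formula of \cite{LLN} gives a density $\Theta$ at each point of a crack. We first show that extending a crack releases at most $\Theta$ per unit length (Lemma \ref{lem_release}). Thus $\Theta\ge1$ at every tip, and the crack is close to a half-line at all small scales there. The main difficulty is to prevent this half-line from turning as the scale decreases, uniformly for all nearby tips.

For this purpose we localize the energy balance, which requires showing that the growth elsewhere in the body acts on a given tip like a load of bounded variation (Lemma \ref{lem_local}). We deduce that the crack is almost minimal in each ball $B(x,r)$ around a tip, \emph{for the load which was applied when the crack entered this ball}. The minimality defects are summable over a geometric sequence of radii (Proposition \ref{prop_adapted}). The usual decay arguments would need their square roots to be summable, which we cannot expect. We use instead the fact that the stress of the opening mode vanishes on the lips of the crack. Moving the crack by an angle $\beta$ therefore moves the axis of the mode by $O(\beta^2)$ only, and this is summable (Proposition \ref{prop_tip}).

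Several ingredients come from earlier work. Besides the monotonicity formula, we use the continuity theorem of \cite{Ch}. Dual estimates by cutting off the Airy function appear in \cite{BCL}, and the surgery of Lemma \ref{lem_arc} is in the spirit of \cite{Bo,CLLS}. The first-order insensitivity of the opening mode is familiar from the expansions of Cotterell and Rice \cite{CR}. The instability of the sliding mode is known \cite{AL,CFM,LLN}; we include a short proof of the version that we need.

\section{Preliminaries}

We identify $\R^2$ with $\mathbb C$ and write $B_r=B(0,r)$. Unless otherwise stated, $C$ and the constants implied by $\lesssim$ depend only on $\lambda$ and $\mu$.

\medskip
\noindent{\bf Cracks.}
We use the following classical facts \cite{Fa,Na}. A crack is arcwise connected and locally connected, and its nonempty relatively open subsets have positive length. If $K\subset L$ are cracks, the union of $K$ with any family of components of $L\setminus K$ is a crack. If moreover $K\ne L$, there is a point $x\in L\setminus K$ such that $L\setminus\{x\}$ is connected. By Go\l\k{a}b's theorem, the length is continuous along monotone sequences of cracks.

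\medskip
\noindent{\bf The dual formulation.}
Let $H$ be the space of symmetric matrix fields in $L^2(\Omega)$, with the product $\langle\sigma,\sigma'\rangle=\int_\Omega\A^{-1}\sigma:\sigma'$ and the norm $\|\cdot\|$. Let $H_K$ be the closure in $H$ of the fields $\cof D^2\zeta$, where $\zeta\in C^\infty(\R^2)$, $\zeta=0$ near $K$ and $D^2\zeta=0$ near $\partial_N\Omega$. Let $P_K$ be the orthogonal projection onto $H_K$.

A symmetric field on an open set is a symmetrized gradient if and only if it annihilates the smooth, symmetric, divergence-free fields with compact support \cite{Mo}. We apply this in $\R^2\setminus(K\cup\partial_N\Omega)$ to fields extended by zero outside $\Omega$. As $K$ and $\R^2\setminus\overline\Omega$ are connected, we find that $H_K^\perp$ consists of the fields $\A e(v)\in H$ such that $v$ is admissible for $g=0$. Hence, with $f=\A e(g)$, the stress is $P_Kf$ and the energy is
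\[
\EE(f,K):=\|P_Kf\|^2+\HH^1(K).
\]
A field of the form $f=\A e(g)$ is called a \emph{load}. We say that $(f,K)$ is \emph{stable} if $\EE(f,K)\le\EE(f,L)$ for all cracks $L\supset K$. When $K\subset L$, the operator $P_K-P_L$ is an orthogonal projection and
\[
\|P_Kf\|^2-\|P_Lf\|^2=\|(P_K-P_L)f\|^2.
\]
In this language, the continuity theorem of \cite{Ch} says that $P_{K_n}\to P_K$ strongly when cracks $K_n$ of bounded length converge to a crack $K$ in Hausdorff distance. We only need it for monotone sequences.

\medskip
\noindent{\bf Airy functions.}
If $K$ meets $\overline B(x,r/2)$ and is not contained in $B(x,r)$, the functions which vanish near $K$ satisfy the Poincar\'e inequalities
\[
r^{-2}\|w\|_{L^2(B(x,r))}+r^{-1}\|\nabla w\|_{L^2(B(x,r))}\lesssim\|D^2w\|_{L^2(B(x,r))}.
\]
Thus, if $K$ meets $\Omega$, each $\sigma\in H_K$ equals $\cof D^2w$ for a unique $w$ which is a limit in $H^2_{\rm loc}(\Omega)$ of smooth functions vanishing near $K$. We call $w$ the \emph{Airy function} of $\sigma$ and we identify the two. By the Airy function of $(f,K)$, we mean that of $P_Kf$.

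We have $\A^{-1}\sigma:\sigma=c|\sigma|^2+c'\det\sigma$ with $c>0$. Replacing $(\A,g)$ by $(c\A,g/\sqrt c)$, we assume $c=1$. As the determinant is a null Lagrangian, for all $\zeta\in H^2$ with compact support in $\Omega$ and all loads $f$,
\begin{equation}\label{eq_product}
\langle w,\zeta\rangle=\int D^2w:D^2\zeta=\int\Delta w\,\Delta\zeta,\qquad\langle f,\zeta\rangle=0.
\end{equation}

Let $B$ be a disc which meets $K$ and does not contain it. We say that $w$ is a \emph{solution} in $B$ if it is biharmonic in $B\setminus K$ and is a limit in $H^2(B)$ of smooth functions vanishing near $K$. If $\overline B\subset\Omega$ and $f\in H$ is orthogonal to $H^2_0(B\setminus K)$, then $P_Kf$ is a solution in $B$. This applies to all loads.

We also recall the Caccioppoli inequality. If $v$ is a limit in $H^2(B_1)$ of functions vanishing near $K$ and $|\int D^2v:D^2\zeta|\le\eta\|D^2\zeta\|_{L^2}$ for all $\zeta\in H^2_0(B_1\setminus K)$, then
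\begin{equation}\label{eq_cacc}
\|D^2v\|_{L^2(B_{7/8})}\lesssim\|v\|_{L^2(B_1)}+\eta.
\end{equation}
It is obtained as usual with $\zeta=\chi^4v$, for a cut-off function $\chi$.

\medskip
\noindent{\bf The evolution.}
Let $f(t)=\A e(g(t))$. By \eqref{eq_balance} and the continuity properties above, $K(t-)$, $K(t)$ and $K(t+)$ have the same energy for the load $f(t)$. Passing to the limit in \eqref{eq_stability} shows that $(f(t),K(t-))$ is stable. The three sets coincide except at countably many times. \emph{From now on we write $K(t)$ for $K(t+)$}, and $K(0-)$ for the initial crack. Thus
\begin{equation}\label{eq_step}
K(t)\text{ minimizes }\EE(f(t),\cdot)\text{ among the cracks containing }K(t-).
\end{equation}
If $(t_i)$ is a partition of $[s,t]$ whose mesh tends to zero, then
\begin{equation}\label{eq_riemann}
\sum_i\|(P_{K(t_i)}-P_{K(t_{i+1})})f(t_i)\|^2\longrightarrow\HH^1(K(t)\setminus K(s)).
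\end{equation}
Indeed the sum is equal to
\[
\|P_{K(s)}f(s)\|^2-\|P_{K(t)}f(t)\|^2+2\sum_i\int_{t_i}^{t_{i+1}}\langle P_{K(t_{i+1})}f,\dot f\rangle,
\]
and we conclude by dominated convergence and \eqref{eq_balance}.

\medskip
\noindent{\bf The two modes.}
In polar coordinates, with $|\theta|\le\pi$, the opening and sliding modes are
\[
\phi_1=\frac{2}{3\sqrt\pi}\,r^{3/2}\cos^3\frac\theta2,\qquad
\phi_2=\frac{2}{\sqrt\pi}\,r^{3/2}\cos^2\frac\theta2\,\sin\frac\theta2 .
\]
They are biharmonic off the half-line $\R_-$, where they vanish with their gradient. For a unit vector $\ee$, we denote by $\phi_i^\ee$ the rotated functions, associated with $\R_-\ee$. A \emph{mode} is a function $k_1\phi_1^\ee+k_2\phi_2^\ee$. The energy release rate of $\phi=k_1\phi_1+k_2\phi_2$ is
\begin{equation}\label{eq_irwin}
\int_{\R^2}|D^2(\phi-\phi(\cdot-1))|^2=k_1^2+k_2^2 .
\end{equation}
To check it, note that $\Delta\phi=\pi^{-1/2}\re((k_1+ik_2)z^{-1/2})$ and set $F=\sqrt z-\sqrt{z-1}$. The integral of $(F')^2$ vanishes on each horizontal line other than $\R$. The left-hand side is therefore $\frac2\pi(k_1^2+k_2^2)\int|F'|^2$, and $F$ is a conformal map onto a half of the unit disc.

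\medskip
\noindent{\bf The normalized energy and the flatness.}
For $x\in K$ and a unit vector $\ee$, we set
\[
\omega_w(x,r)=\frac1r\int_{B(x,r)}|D^2w|^2,\qquad
\beta_K(x,r,\ee)=\sup_{\substack{z\in K-x\\0<|z|\le r}}\Big(\frac{|z|}r\Big)^{1/10}\Big|\frac z{|z|}+\ee\Big|.
\]
We omit the subscripts when possible. The set $K\cap\overline B(x,r)$ lies within distance $r\beta(x,r,\ee)$ of $x+\R_-\ee$. Conversely, $\beta$ is small when this distance is small compared to $r$.

\medskip
\noindent{\bf The monotonicity formula.}
Let $w$ be a solution in $B(x,R)$, with $x\in K$. For $s<\log R$, we put $W(s,\theta)=e^{-3s/2}w(x+e^{s+i\theta})$ and
\begin{align*}
D(s)&=\int\big(W_{ss}^2+2W_{s\theta}^2+\tfrac12W_s^2\big)\dd\theta+\int\big(W_{\theta\theta}^2-\tfrac52W_\theta^2+\tfrac9{16}W^2\big)\dd\theta,\\
M(s)&=\omega(x,e^s)+\int\big(W_\theta^2-\tfrac32W^2-W_s^2-\tfrac52WW_s-WW_{ss}\big)\dd\theta.
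\end{align*}
The second integral in $D$ is nonnegative for a function of $\theta$ which has a double zero. Indeed, after antiperiodic extension from this zero, its symbol is $(n^2-\frac14)(n^2-\frac94)$ with $n\in\mathbb Z+\frac12$. It vanishes only for the angular part of a mode.

\begin{theorem}[{\cite[Section 3]{LLN}}]\label{thm_LLN}
The function $M$ is nonnegative and locally absolutely continuous. For almost every $s$, we have $M'=D$ and
\[
M\ge\int\big(W_\theta^2+\tfrac34W^2+W_s^2-WW_s-WW_{ss}\big)\dd\theta .
\]
\end{theorem}

We will work with
\[
\Theta_w(x,r)=3\int_{\log r-1}^{\log r}M(s)\dd s,\qquad\Theta_w(x)=\lim_{r\to0}\Theta_w(x,r).
\]
The first quantity is nondecreasing in $r$. For fixed $r$, it is a continuous quadratic form of $w(x+\cdot)\in H^2(B_r)$. It equals $k_1^2+3k_2^2$ for a mode.

By Theorem \ref{thm_LLN}, the $L^2(\mathrm d\theta)$ norms of $W$ and of its derivatives up to order two are bounded by $C(M+D)^{1/2}$. Hence $\omega(x,e^s)\lesssim\int_{-\infty}^se^{s'-s}(M+D)\dd s'\lesssim M(s)$, and
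\begin{equation}\label{eq_compare}
\omega(x,r/3)\lesssim\Theta(x,r)\lesssim\omega(x,r),\qquad\omega(x,\rho)\lesssim\omega(x,r)\quad\text{for }\rho\le r.
\end{equation}
Together with interior estimates and Morrey's lemma, this shows that solutions are locally bounded in $C^{1,1/2}$ in terms of their energy. They vanish with their gradient everywhere on $K$. Moreover, for the Airy function of a load $f$,
\begin{equation}\label{eq_bound}
\omega(x,r)\lesssim\|f\|^2/r_*\qquad\text{for }x\in K,\quad r\le r_*:=\tfrac13\min(\dist(x,\partial\Omega),\diam K).
\end{equation}

\begin{lemma}\label{lem_rigid}
For each $\eps>0$, there is $\delta>0$ with the following property. Let $w$ be a solution in $B(x,r/\delta)$, with $x\in K$ and $\Theta(x,\delta r)\ge(1-\delta)\Theta(x,r/\delta)>0$. Then there is a mode $\phi=k_1\phi_1^\ee+k_2\phi_2^\ee$ such that
\[
k_1^2+3k_2^2=\Theta(x,r),\qquad\omega_{w-\phi(\cdot-x)}(x,r)\le\eps\,\Theta(x,r),\qquad\beta(x,r,\ee)\le\eps.
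\]
\end{lemma}

\begin{proof}
Consider a sequence with $\delta\to0$, normalized by $x=0$, $r=1$ and $\Theta(0,1)=1$. By \eqref{eq_compare}, a subsequence converges weakly in $H^2_{\rm loc}(\R^2)$ and in $C^1_{\rm loc}$. We may assume that the cracks converge to a set $K_\infty$. This set meets every circle centred at $0$, and the limit vanishes on it with its gradient.

Since $D\to0$ in $L^1_{\rm loc}(\R)$, the limit $W$ does not depend on $s$, and its angular integral vanishes by lower semicontinuity. The limit is thus a mode. The convergence $D\to0$ also gives the convergence of the $L^2$ norms of the second derivatives of $W$. So the convergence is strong in $H^2$ on annuli, and then on balls by \eqref{eq_compare}. In particular $k_1^2+3k_2^2=1$. The angular part of a nonzero mode has only one double zero, so $K_\infty=\R_-\ee$.
\end{proof}

\begin{lemma}[Decay between two arms]\label{lem_arms}
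There is $\kappa\in(0,1)$ such that the following holds for a solution $w$ and a point $z\in K$.
\begin{enumerate}[label=\roman*)]
\item If for each $\rho\in[r_1,r_2]$, the set $K\cap\partial B(z,\rho)$ has diameter at least $\rho/2$, then $\omega(z,r_1)\lesssim(r_1/r_2)^\kappa\omega(z,r_2)$.
\item Let $d=|z-x|>0$ and $\eps\le1/100$. Assume that $K$ contains an arc from $\overline B(x,d/2)$ to $\partial B(x,2d)$ which lies, as well as $z$, within distance $\eps d$ of a half-line issued from $x$. Then
\[
\omega(z,\rho)\lesssim(\rho/d)^\kappa\omega(z,d/4)\ \text{ for }10\eps d\le\rho\le d/4,\qquad\Theta(z)\lesssim\eps^\kappa\omega(z,d/4).
\]
\item For each $c>0$, the set $\{\Theta\ge c\}\subset K$ is locally finite.
\end{enumerate}
\end{lemma}

\begin{proof}
In i), we have $\beta(z,\rho,\ee)\ge1/4$ for all $\ee$. Lemma \ref{lem_rigid} gives a fixed $\delta$ such that $\Theta(z,\delta\rho)\le(1-\delta)\Theta(z,\rho/\delta)$ for $r_1\le\rho\le\delta r_2$. We iterate and use \eqref{eq_compare}. In ii), the arc crosses $\partial B(z,\rho)$ on both sides of $z$ for $10\eps d\le\rho\le d/4$, so i) applies.

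For iii), let $x\in K$. If $\Theta(x)=0$, then $\Theta<c$ near $x$ by upper semicontinuity. If $\Theta(x)>0$, Lemma \ref{lem_rigid} applies at all small scales, and ii) shows that $\Theta(z)\to0$ as $z\to x$, $z\neq x$.
\end{proof}

\section{The Release Lemma}

\subsection{Adding and removing a piece of crack}

\begin{lemma}\label{lem_surgery}
Let $K$ and $L$ be cracks, let $f\in H$ and let $w$ be the Airy function of $(f,K)$. Let $\psi\in C_c^\infty(\Omega)$ be supported in a set $S$.
\begin{enumerate}[label=\roman*)]
\item If $K\subset L$ and $\psi=1$ near $\overline{L\setminus K}$, then $\|(P_K-P_L)f\|\le\|D^2(\psi w)\|_{L^2}$.
\item Assume that $f$ is a load, that $\psi=1$ near $\overline{K\setminus L}$ and that $\|D^2(\psi v)\|_{L^2}\lesssim\|D^2v\|_{L^2(S)}$ for all $v\in H_L$. Then
\[
\|P_Lf\|^2\le\|P_Kf\|^2+C\int_S|D^2w|^2.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Item i) holds because $w-\psi w\in H_L$. For ii), let $v=P_Lf$. Then $v-\psi v\in H_K$, and \eqref{eq_product} gives $\|v\|^2=\langle v-\psi v,f\rangle=\langle v-\psi v,w\rangle$. Therefore
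\[
\|v\|^2-\|w\|^2=-\|v-w\|^2-2\langle\psi v,w\rangle\le-\|v-w\|^2+C\|D^2v\|_{L^2(S)}\|D^2w\|_{L^2(S)}.
\]
We conclude by writing $v=w+(v-w)$ and using Young's inequality.
\end{proof}

Suppose for instance that $\overline B(z,2r)\subset\Omega$, that $K$ and $L$ contain $z$ and leave $B(z,2r)$, and that they agree outside $\overline B(z,r)$. Then ii) and the Poincar\'e inequality give
\begin{equation}\label{eq_surgery}
\|P_Lf\|^2\le\|P_Kf\|^2+Cr\,\omega(z,2r).
\end{equation}
The next lemma is the sharp form of i).

\begin{lemma}[Release Lemma]\label{lem_release}
Let $K\subset K'$ be cracks and let $U\subset\Omega$ be an open set containing $\overline{K'\setminus K}$. Let $f\in H$ be orthogonal to $H^2_0(U\setminus K)$. Assume that $\Theta_{P_Lf}(z)\le\Lambda$ for every crack $L$ with $K\subset L\subset K'$ and every $z\in L\setminus K$. Then
\[
\|(P_K-P_{K'})f\|^2\le\Lambda\,\HH^1(K'\setminus K).
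\]
\end{lemma}

\begin{proof}
Take a dense sequence in $K'$. Starting from $K$, join each point in turn to the set already built, by an arc of $K'$ stopped at its first contact with this set. We get an increasing sequence of cracks converging to $K'$. It is thus enough to treat the case $K'=K\cup\gamma([0,l_0])$, where $\gamma$ is an arc parametrized by length which meets $K$ only at $\gamma(0)$.

Let $K_l=K\cup\gamma([0,l])$, $w_l=P_{K_l}f$ and $G(l)=\|w_0-w_l\|^2$. By Lemma \ref{lem_surgery} i), for small $r$,
\[
0\le G(l+r)-G(l)=\|w_l-w_{l+r}\|^2\lesssim r\,\omega_{w_l}(\gamma(l),2r).
\]
So $G$ is Lipschitz by \eqref{eq_compare}. We fix $l\in(0,l_0)$ where $G$ and $\gamma$ are differentiable and $|\gamma'|=1$, and we prove that $G'(l)\le\Lambda$. We may assume $\gamma(l)=0$ and $\gamma'(l)=1$.

If $\Theta_{w_l}(0)=0$, then $G'(l)=0$. Otherwise, Lemma \ref{lem_rigid} shows that along a sequence $r\to0$, the functions $r^{-3/2}w_l(r\,\cdot)$ converge in $H^2_{\rm loc}$ to a mode $\phi=k_1\phi_1+k_2\phi_2$ with $k_1^2+3k_2^2\le\Lambda$. The sets $K_{l+r}/r$ converge locally to $(-\infty,1]$. Let $\chi_N$ be a standard cut-off function between $B_N$ and $B_{2N}$, with $N\ge2$. Let $\tilde\phi$ be a smooth approximation of $\phi(\cdot-1)$ in $H^2(B_{2N})$ which vanishes near $(-\infty,1]$. For small $r$, the function
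\[
w_l-\chi_N(\cdot/r)\big(w_l-r^{3/2}\tilde\phi(\cdot/r)\big)
\]
belongs to $H_{K_{l+r}}$. Hence $G'(l)\le\int|D^2(\chi_N(\phi-\tilde\phi))|^2$. We let $\tilde\phi\to\phi(\cdot-1)$ and then $N\to\infty$. By \eqref{eq_irwin}, $G'(l)\le k_1^2+k_2^2\le\Lambda$.
\end{proof}

\subsection{Where the crack grows}

We say that $x\in\Omega$ is \emph{active at $t-$} if it belongs to the closure of $K(t-)\setminus K(s)$ for all $s<t$. Tips of the first kind are active.

\begin{proposition}\label{prop_active}
If $x$ is active at $t-$, the Airy function of $(f(t),K(t-))$ satisfies $\Theta(x)\ge1$. In particular, the set of points which are active at $t-$ is locally finite in $\Omega$.
\end{proposition}

\begin{proof}
Assume that $\Theta(x,r)<\Lambda<1$ for some small $r$. By continuity, there are $s_0<t$ and $\rho>0$ such that
\[
\Theta_{P_Lf(s)}(z)\le\Theta_{P_Lf(s)}(z,r)\le\Lambda
\]
whenever $K(s_0)\subset L\subset K(t-)$, $s_0\le s\le t$ and $z\in L\cap B(x,2\rho)$. We may also assume that $\HH^1(K(t-)\setminus K(s_0))<\rho/2$.

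Let $s<t$ and let $(t_i)$ be a partition of $[s_0,s]$. Let $N_i$ be the union of the components of $K(t_{i+1})\setminus K(t_i)$ which meet $B(x,\rho)$, and let $F_i$ be the union of the other ones. Note that $N_i\subset B(x,2\rho)$. We first add $F_i$ to $K(t_i)$ and use the stability. We then add $N_i$ and use Lemma \ref{lem_release}. This gives
\[
\|(P_{K(t_i)}-P_{K(t_{i+1})})f(t_i)\|^2\le\HH^1(F_i)+\Lambda\HH^1(N_i).
\]
By \eqref{eq_riemann}, $\sum_i\HH^1(N_i)$ tends to zero with the mesh. So $K(s)\setminus K(s_0)$ does not meet $B(x,\rho)$ for any $s<t$, and $x$ is not active. The last assertion follows from Lemma \ref{lem_arms} iii).
\end{proof}

\subsection{Regularity of the jumps}

In this subsection we fix $t$ and write $K=K(t)$, $K^-=K(t-)$ and $f=f(t)$.

\begin{lemma}\label{lem_tree}
Let $B$ be a disc with $\overline B\subset\Omega$ and $K\cap\partial B$ finite, and let $Y=K^-\cup(K\setminus B)$. Assume that $\Theta_{P_Lf}\le\Lambda<1$ on $L\cap B$ for every crack $L$ with $Y\subset L\subset K$. Then $K$ is obtained from $Y$ by adding at most $\#((K\setminus K^-)\cap\partial B)$ arcs, each of which meets the preceding set only at its endpoints. Moreover, $K\setminus\{z\}$ is disconnected for all $z\in K\setminus Y$.
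\end{lemma}

\begin{proof}
Each component of $Y$, except the one containing $K^-$, contains a point of $(K\setminus K^-)\cap\partial B$. As long as there are several components, we add an arc of $K$ which joins two of them and meets the current set only at its endpoints. We end with a crack $L$, which is disconnected by the removal of any point of $L\setminus Y$. By \eqref{eq_step} and Lemma \ref{lem_release}, $\HH^1(K\setminus L)\le\Lambda\HH^1(K\setminus L)$. Hence $L=K$.
\end{proof}

\begin{lemma}\label{lem_arc}
There is $\eps_0>0$ such that the following holds. Let $\gamma:[0,l_0]\to K$ be an arc parametrized by length such that $\gamma((0,l_0))$ is relatively open in $K$ and disjoint from $K^-$. Let $z=\gamma(0)$ and $\overline B(z,r)\subset\Omega$. Assume that $\gamma$ leaves $B(z,r)$, that $z$ is joined to $\partial B(z,r)$ by an arc of $K\setminus\gamma((0,l_0])$, and that $\omega(z,r)\le\eps_0$. Then $\gamma$ has a right derivative of norm one at $0$, and
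\[
\Big|\gamma'(0)-\frac{\gamma(l)-z}l\Big|^2\lesssim(l/r)^\kappa\omega(z,r)\qquad\text{for }0<l\le r/2 .
\]
\end{lemma}

\begin{proof}
Let $\rho\le r/2$. Let $y$ be the first point of $\gamma$ on $\partial B(z,\rho)$, and let $y'$ be a point of the other arc on this circle. Replacing the open subarc of $\gamma$ from $z$ to $y$ by the segment $[y,y']$ gives a crack containing $K^-$. By \eqref{eq_step}, \eqref{eq_surgery} and \eqref{eq_compare}, we have $\rho\le|y-y'|+C\eps_0\rho$. Thus $|y-y'|\ge\rho/2$, and Lemma \ref{lem_arms} i) gives $\omega(z,\rho)\lesssim(\rho/r)^\kappa\omega(z,r)$ for all $\rho\le r$.

Next we replace $\gamma((0,l))$ by its chord. With $v_l=(\gamma(l)-z)/l$, we get in the same way
\[
\frac1l\int_0^l|\gamma'-v_l|^2=1-|v_l|^2\lesssim(l/r)^\kappa\omega(z,r).
\]
This bounds $|v_l-v_{l'}|$ for $l/2\le l'\le l$, and we sum over dyadic scales.
\end{proof}

When the lemma applies with the same $r$ at all points of a subarc, the difference quotients converge uniformly, so this subarc is of class $C^1$.

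\begin{proposition}\label{prop_jump}
At a tip of the second kind, we have $\Theta\ge1$. The set $K$ is regular at all but countably many points of $\Omega\cap K\setminus K^-$.
\end{proposition}

\begin{proof}
Let $z\in\Omega\cap K\setminus K^-$ satisfy $\Theta(z,r)<1$ for some small $r$. For almost every $\rho$, the disc $B=B(z,\rho)$ is such that $K\cap\partial B$ is finite. If $L$ is a crack with $K\setminus B\subset L\subset K$, then $\|P_Lf-P_Kf\|^2=O(\rho)$ by Lemma \ref{lem_surgery} i) and \eqref{eq_bound}. By the continuity of $\Theta(\cdot,r)$, Lemma \ref{lem_tree} applies for small $\rho$. So $z$ is not a tip, and $K$ is a finite graph near $z$.

By Lemma \ref{lem_arms} iii), $\Theta=0$ outside a countable set. Thus, with countably many exceptions, a point of $\Omega\cap K\setminus K^-$ satisfies $\Theta=0$ and lies inside an edge of such a graph. Lemma \ref{lem_arc} applies with the same $r$ at all nearby points, so $K$ is a $C^1$ curve there.
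\end{proof}

\section{Control of the direction by the minimality defect}

\begin{definition}
Let $f$ be a load. We say that $(f,K)$ is \emph{$h$-minimal} in $B(x,r)$ if $\EE(f,K)\le\EE(f,L)+hr$ for every crack $L$ which agrees with $K$ outside $B(x,r)$.
\end{definition}

The quantities $h$, $\omega$, $\Theta$ and $\beta$ are invariant under the scaling $w\mapsto r^{-3/2}w(x+r\,\cdot)$. We will often assume that $x=0\in K$, $r=1$, $\overline B_1\subset\Omega$ and $K\not\subset B_1$.

Given a unit vector $\ee$ and $0<\beta<1/10$, we introduce the regions
\[
\CC_j=\big\{z\in\overline B_1:\ \big|z+|z|\ee\big|\le j\beta|z|^{9/10}\big\},\qquad j=1,2,3.
\]
Thus $\beta_K(0,1,\ee)\le\beta$ means that $K\cap\overline B_1\subset\CC_1$. The set $\CC_2$ contains $B_{\beta^{10}}$ and is a neighborhood of $\CC_1$ in $\overline B_1$. We fix a smooth function $\psi$ on $\overline B_1$, equal to $1$ on $\CC_2$ and to $0$ outside $\CC_3$, with $|D^j\psi|\lesssim(\beta|z|^{9/10})^{-j}$ for $j\le2$.

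The circle $\partial B_\rho$ meets $\CC_3$ along an arc of length at most $C\beta\rho^{9/10}$. Suppose that $v$ and $\nabla v$ vanish at a point of each of these arcs, or that $v$ is a limit in $H^2$ of such functions. Integrating along the arcs gives, for $\rho\le1$,
\begin{equation}\label{eq_hardy}
\|\psi v\|_{H^2(B_\rho)}+\beta^{-2}\|\psi v\|_{L^2(B_\rho)}\lesssim\|D^2v\|_{L^2(\CC_3\cap B_\rho)}.
\end{equation}
We have $|D^2\phi_2^\ee|\lesssim|z|^{-1/2}$, whereas $|D^2\phi_1^\ee|\lesssim|z|^{-1/2}\big|z/|z|+\ee\big|$. In polar coordinates, we find
\begin{equation}\label{eq_horn}
\int_{\CC_3}|z|^{-1}\lesssim\beta,\qquad\int_{\CC_3}|D^2\phi_1^\ee|^2\lesssim\beta^3 .
\end{equation}

\begin{lemma}\label{lem_direction}
Let $(f,K)$ be $h$-minimal in $B_1$, with Airy function $w$, $0\in K$ and $\beta_K(0,1,\ee)\le\beta$. Let $\phi=k_1\phi_1^\ee+k_2\phi_2^\ee$ and
\[
\eta=\|D^2(w-\phi)\|_{L^2(B_{3/4})}+|k_2|\beta^{1/2}+\beta^{3/2}+h^{1/2}.
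\]
If $\beta+\eta$ is small enough, there is a unit vector $\ee'$ such that $|\ee'-\ee|\le2\beta$ and
\begin{gather}
\big|z+|z|\ee'\big|\lesssim\eta\quad\text{for all }z\in K\cap\overline B_{1/4},\label{eq_chord}\\
\big|(k_1^2+k_2^2+2ik_1k_2)\ee-\ee'\big|\lesssim\eta.\label{eq_J}
\end{gather}
Here the constants may also depend on an upper bound for $|k_1|+|k_2|$.
\end{lemma}

\begin{proof}
\emph{Step 1. The length excess.}
Let $L$ be a crack which contains $0$, agrees with $K$ outside $\overline B_{1/2}$ and satisfies $L\cap\overline B_1\subset\CC_1$. We apply Lemma \ref{lem_surgery} ii) with $S=\CC_3\cap B_{3/4}$ and with the product of $\psi$ by a fixed cut-off function. By \eqref{eq_hardy}, \eqref{eq_horn} and the $h$-minimality,
\[
\HH^1(K)\le\HH^1(L)+C\eta^2.
\]
Take first $L=(K\setminus B_{1/2})\cup(\CC_1\cap\partial B_{1/2})\cup[0,-\ee/2]$. We obtain $\HH^1(K\cap B_{1/2})\le\frac12+C(\beta+\eta^2)$. By the coarea inequality, there is $\rho\in(\frac25,\frac12)$ such that $K\cap\partial B_\rho$ is a single point $-\rho\ee'$. The sets $K\setminus B_\rho$ and $K'=K\cap\overline B_\rho$ are then connected. Replacing $K'$ by $[0,-\rho\ee']$ gives
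\begin{equation}\label{eq_length}
\HH^1(K')\le\rho+C\eta^2.
\end{equation}
Let $\tau$ be the unit tangent of $K'$, oriented so that $\tau\cdot\ee'\ge0$. The projection of $K'$ onto $\R\ee'$ contains $[0,-\rho\ee']$, so $\int_{K'}\tau\cdot\ee'\ge\rho$. Hence $\int_{K'}|\tau-\ee'|^2\lesssim\eta^2$. The projection of $K'$ onto $\R i\ee'$ is therefore an interval of length $O(\eta)$. With \eqref{eq_length}, this proves \eqref{eq_chord}.

\smallskip
\emph{Step 2. The first variation.}
Let $X(z)=\chi(|z|)c$, where $c$ is a unit vector and $\chi$ is a fixed smooth function which decreases from $1$ to $0$ on $[\frac18,\frac14]$. Let $\Phi_t=\mathrm{id}+tX$. The map $v\mapsto v\circ\Phi_t^{-1}$ is a bijection from $H_K$ onto $H_{\Phi_t(K)}$. By \eqref{eq_product}, it preserves $\langle v,f\rangle$, and
\[
\|v\circ\Phi_t^{-1}\|^2=\|v\|^2+tQ(v)+O(t^2)\|D^2v\|_{L^2(B_{1/2})}^2,
\]
where
\[
Q(v)=\int(\Delta v)^2\dv X-2\Delta v\,(2D^2v:DX+\nabla v\cdot\Delta X).
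\]
Now $\|P_{\Phi_t(K)}f\|^2$ is the maximum of $2\langle v,f\rangle-\|v\circ\Phi_t^{-1}\|^2$ over $v\in H_K$. Since $2\langle v,f\rangle-\|v\|^2=\|w\|^2-\|v-w\|^2$, Young's inequality gives
\[
\|P_{\Phi_t(K)}f\|^2\le\|w\|^2-tQ(w)+Ct^2 .
\]
We also have $\HH^1(\Phi_t(K))\le\HH^1(K)+t\int_K\tau\cdot DX\tau+Ct^2$. The $h$-minimality with $t=\pm\eta$ yields
\begin{equation}\label{eq_firstvar}
\Big|Q(w)-\int_K\tau\cdot DX\tau\dd\HH^1\Big|\lesssim\eta.
\end{equation}
The coarea inequality and \eqref{eq_length} give $\int_K|\chi'(|z|)|=1+O(\eta^2)$. By Step 1, the integral in \eqref{eq_firstvar} is therefore $c\cdot\ee'+O(\eta)$.

The Poincar\'e inequality for $w-(1-\psi)\phi$ and \eqref{eq_hardy} show that $\|w-\phi\|_{H^2(B_{1/2})}\lesssim\eta$. So $Q(w)=Q(\phi)+O(\eta)$, and it remains to compute $Q(\phi)$. This is the classical $J$-integral \cite{BR}. Take $\ee=1$ and set $p=\Delta\phi$. Off $\R_-$, the integrand is the divergence of
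\[
p^2X-2p\nabla(X\cdot\nabla\phi)+2(X\cdot\nabla\phi)\nabla p .
\]
On each lip, with outer normal $n$, the flux is $-p^2X\cdot n$, and the two contributions cancel. By homogeneity, the flux through a small circle is
\[
Q(\phi)=\int_{\partial B_1}(2p\nabla\phi-p^2z)\cdot c .
\]
On $\partial B_1$, we have $p=\pi^{-1/2}(k_1\cos\frac\theta2+k_2\sin\frac\theta2)$ and
\[
2\nabla\phi-pz=\big(p,\ 2\pi^{-1/2}k_2\cos\tfrac\theta2\big).
\]
Hence $Q(\phi)=(k_1^2+k_2^2,\,2k_1k_2)\cdot c$, and \eqref{eq_J} follows.
\end{proof}

\begin{lemma}[The sliding mode is unstable]\label{lem_sliding}
Let $(f,K)$ be stable, with Airy function $w$, and let $x\in K\cap\Omega$. Then no sequence $r_n^{-3/2}w(x+r_n\cdot)$ with $r_n\to0$ converges to $\pm\phi_2^\ee$.
\end{lemma}

\begin{proof}
Suppose that the limit is $\phi_2$. Let $\alpha>0$ be small and let $S=[0,e^{i\alpha}]$. By stability, $\|(P_K-P_{K\cup(x+r_nS)})f\|^2\le r_n$. By \eqref{eq_bound}, we can rescale and pass to the limit, weakly in $H^2_{\rm loc}$ and in $C^1_{\rm loc}$. We get a function $\zeta_2$ such that
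\[
\nabla\zeta_2=\nabla\phi_2\quad\text{on }\R_-\cup S,\qquad\int_{\R^2}|D^2\zeta_2|^2\le1 .
\]
Here we used that $\int\det D^2\zeta=0$ when $D^2\zeta\in L^2(\R^2)$.

Let $\zeta_1=\phi_1-\phi_1(\cdot-e^{i\alpha})$. The distribution $\Delta^2\phi_1$ is homogeneous of degree $-5/2$. It is annihilated by multiplication by the second coordinate, since $\Delta\phi_1$ vanishes on both lips. Its Fourier transform therefore has modulus $c|\xi_1|^{1/2}$. By Plancherel's formula in polar coordinates, and by \eqref{eq_irwin} for the value of the constant,
\[
\int_{\R^2}|D^2\zeta_1|^2=\frac1\pi\int_0^{2\pi}|\cos\theta\,\cos(\theta-\alpha)|\dd\theta=\cos\alpha+O(\alpha^3).
\]
Set $v=\partial_1\zeta_1+\partial_2\zeta_2$. By Plancherel's formula and the Cauchy--Schwarz inequality,
\begin{equation}\label{eq_upper}
\int|\nabla v|^2\le\int|D^2\zeta_1|^2+\int|D^2\zeta_2|^2\le2-\frac{\alpha^2}2+O(\alpha^3).
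\end{equation}

A direct computation gives $\partial_1\phi_1+\partial_2\phi_2=2\pi^{-1/2}\re\sqrt z$. So on $\R_-\cup S$, we have $v=2\pi^{-1/2}\re\sqrt z-v_1$, where $v_1=\partial_1\phi_1(\cdot-e^{i\alpha})$. In polar coordinates around $e^{i\alpha}$, we have $v_1=\pi^{-1/2}\rho^{1/2}\cos^3\frac\theta2$, and $\R_-\cup S$ lies in the region $\pi-|\theta|\le C\alpha/(1+\rho)$. Cutting off $v_1$ in a region twice as wide produces a function whose Dirichlet integral is $O(\alpha^5)$.

Hence $\int|\nabla v|^2\ge I-O(\alpha^{5/2})$, where $I$ is the least Dirichlet integral of a function equal to $2\pi^{-1/2}\re\sqrt z$ on $\R_-\cup S$. In the variable $\sqrt z$, Green's formula shows that $I$ is four times the half-plane capacity of a unit segment which makes an angle $a\pi$ with the boundary, where $a=\frac12-\frac\alpha{2\pi}$. This capacity is $\frac12(\frac a{1-a})^{1-2a}$; see \cite[Section 3.4]{La}. Thus $I=2-4\alpha^2/\pi^2+O(\alpha^4)$. Since $\pi^2>8$, this contradicts \eqref{eq_upper} for small $\alpha$.
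\end{proof}

\begin{corollary}\label{cor_critical}
Let $(f,K)$ be stable, with Airy function $w$, and let $x\in K\cap\Omega$ satisfy $\Theta(x)>0$. Assume that there are $r_n\to0$, $h_n\to0$ and pairs $(f_n,K_n)$ which are $h_n$-minimal in $B(x,r_n)$. Assume also that $K_n=K$ in $B(x,2r_n)$ and that their Airy functions satisfy $\omega_{w_n-w}(x,r_n)\to0$. Then $\Theta(x)=1$.
\end{corollary}

\begin{proof}
By Lemma \ref{lem_rigid}, a subsequence of $r_n^{-3/2}w(x+r_n\cdot)$ converges to a mode with $k_1^2+3k_2^2=\Theta(x)$, and the flatness tends to zero. Lemma \ref{lem_direction} gives $k_1^2+k_2^2=1$ and $k_1k_2=0$. Lemma \ref{lem_sliding} excludes $k_1=0$.
\end{proof}

\section{Joint decay at a tip}

For $a\in\mathbb C\setminus\{0\}$, we set $\hat a=a/|a|$ and $p_a=|a|\phi_1^{\hat a}$. The derivative of $\phi_1^\ee$ with respect to the angle of $\ee$ is $\frac12\phi_2^\ee$, and $|\cos|^3$ is of class $C^2$. Hence, for $\frac12\le|a|\le2$ and small $k_1,k_2$, there is $a'$ with $|a'-a|\lesssim|k_1|+|k_2|$ and
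\begin{equation}\label{eq_taylor}
|p_a+k_1\phi_1^{\hat a}+k_2\phi_2^{\hat a}-p_{a'}|\lesssim(k_1^2+k_2^2)|z|^{3/2}.
\end{equation}
The map $a\mapsto p_a$ is an injective immersion, so it is bi-Lipschitz from this annulus into $L^2(B_1)$. We measure the distance to an opening mode by
\[
E_w(r,a)=r^{-5/2}\|w-p_a\|_{L^2(B_r)} .
\]

We need the classical expansion at a straight tip \cite{Ko,Gr}. Let $\zeta\in H^2(B_{1/2})$ vanish with its gradient on $\R_-$ and satisfy $\Delta^2\zeta=F\in L^2$ off $\R_-$. Then there are $k_1,k_2$ such that
\begin{equation}\label{eq_williams}
|k_1|+|k_2|+\sup_{B_{1/4}\setminus\R_-}|z|^{1/4}|D^2(\zeta-k_1\phi_1-k_2\phi_2)|\lesssim\|\zeta\|_{L^2}+\|F\|_{L^2}.
\end{equation}
This is because the first singular exponent of the slit is $3/2$ and the next one is $2$.

\begin{lemma}\label{lem_excess}
There is $q\in(0,1/4)$ such that the following holds. Let $w$ be a solution in $B_1$, with $0\in K$. Let $\frac34\le|a|\le\frac32$, $\beta_K(0,1,\hat a)\le\beta$ and $E=E_w(1,a)$. If $\beta+E$ is small enough, then
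\begin{equation}\label{eq_H2}
\|D^2(w-p_a)\|_{L^2(B_{3/4})}\lesssim E+\beta^{3/2},
\end{equation}
and there is $a'$ with $\frac12\le|a'|\le2$ and $E_w(q,a')\le\frac12E+C\beta^2$.
\end{lemma}

\begin{proof}
We assume $\hat a=1$. Let $v=w-(1-\psi)p_a$. For $\zeta\in H^2_0(B_1\setminus K)$, the function $(1-\psi)\zeta$ vanishes near $\R_-$. Hence
\[
\int D^2v:D^2\zeta=\int D^2(\psi p_a):D^2\zeta-\int D^2p_a:D^2(\psi\zeta).
\]
This is $O(\beta^{3/2})\|D^2\zeta\|_{L^2}$ by \eqref{eq_hardy} and \eqref{eq_horn}. So \eqref{eq_H2} follows from \eqref{eq_cacc}. In particular,
\[
\|D^2w\|_{L^2(\CC_3\cap B_{3/4})}\lesssim E+\beta^{3/2}.
\]

We now gain a factor $\beta^{1/2}$ by duality. We fix a domain $U$ with $B_{1/2}\setminus\R_-\subset U\subset B_{3/4}\setminus\R_-$ whose image by $\sqrt z$ has a smooth boundary. Let $\tilde w$ be the biharmonic function in $U$ such that $\tilde w-(1-\psi)w\in H^2_0(U)$. Given $F\in L^2(U)$, let $\zeta\in H^2_0(U)$ solve $\Delta^2\zeta=F$. By \eqref{eq_williams} near $0$ and the $H^4$ estimates elsewhere, $|D^2\zeta|\lesssim|z|^{-1/2}\|F\|_{L^2}$. As $(1-\psi)\zeta\in H^2_0(B_1\setminus K)$,
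\begin{align*}
\int_UF\,((1-\psi)w-\tilde w)&=\int D^2\zeta:D^2((1-\psi)w)\\
&=\int D^2(\psi\zeta):D^2w-\int D^2\zeta:D^2(\psi w).
\end{align*}
By \eqref{eq_hardy} and \eqref{eq_horn}, this is at most $C\beta^{1/2}(E+\beta^{3/2})\|F\|_{L^2}$. Using \eqref{eq_hardy} again for $\psi w$, we find
\[
\|w-\tilde w\|_{L^2(B_{1/2})}\lesssim\beta^{1/2}E+\beta^2 .
\]
The function $\tilde w-p_a$ is $O(E+\beta^2)$ in $L^2(B_{1/2})$. We apply \eqref{eq_williams} to it, and then \eqref{eq_taylor}. This gives $a'$ such that for all $q<1/4$,
\[
E_w(q,a')\lesssim q^{1/4}(E+\beta^2)+(E+\beta^2)^2+q^{-5/2}(\beta^{1/2}E+\beta^2).
\]
We first fix $q$ small, and then take $\beta+E$ small.
\end{proof}

The constant $q$ is now fixed. The next definition describes the information that the evolution will provide at a tip.

\begin{definition}\label{def_adapted}
Let $w$ be a solution in $B(x,R)$ for a crack $K\ni x$. We say that $(w,K)$ is \emph{$\delta$-adapted} at $(x,r_0,R)$ if there are pairs $(f_n,K_n)_{n\ge0}$, with Airy functions $w_n$, such that:
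\begin{enumerate}[label=\roman*)]
\item $K_n=K$ in $B(x,R)$ and $w_n\to w$ in $H^2(B(x,R))$;
\item $(f_n,K_n)$ is $h_n$-minimal in $B(x,q^nr_0)$;
\item $\sum_n(h_n+d_n)\le\delta$, where $d_n=\omega_{w_{n+1}-w_n}(x,R)^{1/2}$.
\end{enumerate}
\end{definition}

For $\eps\le1$, we denote by $\VV(\ee,\eps)$ the closed convex cone $\{z:|z-|z|\ee|\le\eps|z|\}$.

\begin{proposition}\label{prop_tip}
For each $\eps>0$, there is $\delta>0$ such that the following holds. Assume that $(w,K)$ is $\delta$-adapted at $(x,r_0,R)$, that $r_0\le\delta R$ and that
\[
1\le\Theta_w(x)\le\Theta_w(x,R)\le1+\delta.
\]
Then there is a unit vector $\ee$ such that
\[
K\cap B(x,r_0)\subset x-\VV(\ee,\eps).
\]
Moreover, as $r\to0$, we have $\beta(x,r,\ee)\to0$, and $r^{-3/2}w(x+r\,\cdot)$ converges in $H^2_{\rm loc}$ to $\phi_1^\ee$ or to $-\phi_1^\ee$.
\end{proposition}

\begin{proof}
Let $x=0$ and $r_n=q^nr_0$. We denote by $\bar\delta\ge\delta$ a quantity which does not depend on $n$ and tends to zero with $\delta$.

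\smallskip
\emph{Step 1. Smallness at each scale.}
By \eqref{eq_compare}, $\omega_{w_n-w}(0,r)\lesssim\delta^2$ for all $r\le R$. By Lemma \ref{lem_rigid}, $w_n$ is close in $B_{r_n}$ to a mode with $|k_1^2+3k_2^2-1|\le\delta$, and $K$ is close to the half-line of this mode. Lemma \ref{lem_direction} shows that $k_1^2+k_2^2$ is also close to $1$. Thus $w_n$ is close to $\pm\phi_1^{\ee_n}$ for some $\ee_n$. Comparing consecutive scales shows that the sign does not depend on $n$, and we assume that it is positive.

Let $a_n$ minimize $E_{w_n}(r_n,\cdot)$ on $\{\frac12\le|a|\le2\}$. We set
\[
E_n=E_{w_n}(r_n,a_n),\qquad\beta_n=\beta(0,r_n,\hat a_n),\qquad
\gamma_n=\sup_{\substack{z\in K\\ r_{n+1}\le4|z|\le r_n}}\Big|\frac z{|z|}+\hat a_n\Big|.
\]
We have just seen that $E_n+\beta_n+\gamma_n+\big||a_n|-1\big|\le\bar\delta$ for all $n$.

\smallskip
\emph{Step 2. Three inequalities.}
Lemma \ref{lem_excess} and \eqref{eq_compare} give
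\begin{equation}\label{eq_rec1}
E_{n+1}\le\tfrac12E_n+C\beta_n^2+Cd_n .
\end{equation}
We apply Lemma \ref{lem_direction} with $\phi=p_{a_n}$, for which $k_2=0$. In view of \eqref{eq_H2}, it gives
\begin{equation}\label{eq_rec2}
\gamma_n^2\lesssim E_n^2+\beta_n^3+h_n\lesssim\bar\delta(E_n+\beta_n^2)+h_n .
\end{equation}
Since $K$ meets $\partial B_{r_{j+1}/4}$, we have $|\hat a_{j+1}-\hat a_j|\le\gamma_j+\gamma_{j+1}$. The definition of $\beta$ then shows that $\beta_n\lesssim\sum_{j\ge n-1}q^{(j-n)/10}\gamma_j$ for $n\ge1$. We use the Cauchy--Schwarz inequality and sum over $n\le N$, bounding $\beta_0$ and the terms with $j>N$ by $\bar\delta$. This gives
\begin{equation}\label{eq_rec3}
\sum_{n\le N}\beta_n^2\lesssim\bar\delta^2+\sum_{n\le N}\gamma_n^2 .
\end{equation}

\smallskip
\emph{Step 3. Conclusion.}
Let $S_N=\sum_{n\le N}(E_n+\beta_n^2)$. By \eqref{eq_rec1}--\eqref{eq_rec3}, we have $S_N\lesssim\bar\delta+\bar\delta S_N$. So $S_N\lesssim\bar\delta$ for all $N$. Since $a\mapsto p_a$ is bi-Lipschitz,
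\[
\sum_n|a_{n+1}-a_n|\lesssim\sum_n(E_n+E_{n+1}+d_n)\lesssim\bar\delta .
\]
Thus $a_n$ converges to some $a$, and $|a_n-a|\lesssim\bar\delta$ for all $n$. We take $\ee=\hat a$. The inclusion follows from $\beta_n\le\bar\delta$. As $E_n$ and $\beta_n$ tend to zero, the flatness tends to zero and, by \eqref{eq_H2}, the rescalings of $w$ converge to $p_a$. Finally $|a|=1$ by \eqref{eq_J}, since $h_n\to0$.
\end{proof}

\section{Entrance times and localization estimates}\label{sec_local}

We fix $t_0\in(0,T]$ and a point $x_0$ which is active at $t_0-$. By \eqref{eq_bound}, $\omega$ is bounded near $x_0$, uniformly for the loads $f(t)$ and the cracks containing $K(0-)$. From now on, the constants may depend on this bound. We fix $\eps_1>0$ so small that Lemma \ref{lem_arms} ii) with $\eps=2\eps_1$ gives $\Theta(z)\le1/4$ there.

Let $R>0$ be small. We require that $\overline B(x_0,8R)$ lies in the above neighborhood of $x_0$, does not contain $K(0-)$, and contains no other active point. We say that a point $x$ of a crack is \emph{sharp} if
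\[
\inf_\ee\beta(x,r,\ee)\le\eps_1\qquad\text{for all }r\le4R.
\]
By Proposition \ref{prop_active} and Lemma \ref{lem_rigid}, we can also require that $x_0$ is a sharp point of $K(t_0-)$.

Let $B=B(x_0,R)$. By compactness, there is $b<t_0$ such that $K(b)$ meets $B$ and $K(t_0-)\setminus K(b)$ does not meet $8\overline B\setminus B$. For $s,t\in[b,t_0)$, the set
\[
K[t,s]=(K(t)\cap B)\cup(K(s)\setminus B)
\]
is then a crack. It describes the growth near $x_0$ up to time $t$, when the rest of the body is frozen at time $s$. We set $m(t)=\HH^1(K(t)\cap B)$. We use the same notation when $t$ is replaced by a left limit $t-$, with $b<t\le t_0$.

\subsection{Freezing the rest of the body}

\begin{lemma}\label{lem_local}
There are a bounded nondecreasing function $V$ on $[b,t_0)$, a time $b_1<t_0$ and a constant $C_R$ such that the following holds for $b_1\le s\le s'\le s''<t_0$.
\begin{enumerate}[label=\roman*)]
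\item For every $t$, the Airy functions of $(f(s),K[t,s])$ and $(f(s'),K[t,s'])$ differ by at most $C_R(V(s')-V(s))$ in $H^2(7B)$.
\item We have
\[
\EE(f(s),K[s'',s])\le\EE(f(s),K[s',s])+C_R(V(s'')-V(s))(m(s'')-m(s')).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
In this proof, the constants may depend on $R$ and on $f$.

\smallskip
\emph{Step 1. Local bounds.}
For $\sigma\in H_{K(b)}$ with Airy function $w$, we set $|\sigma|=\|w\|_{L^2(8B)}$. Let $\mathcal S$ be the space of all $\sigma\in H_{K(b)}$ which are orthogonal to $H^2_0(8B\setminus K(b))$. By \eqref{eq_cacc}, $\|w\|_{H^2(7B)}\lesssim|\sigma|$ on $\mathcal S$.

Let $\Pi_s=P_{K[b,s]}$ and let $\sigma\in\mathcal S$ be in the range of $\Pi_s$. Lemma \ref{lem_surgery} i) gives
\begin{equation}\label{eq_near1}
\|\sigma-P_L\sigma\|\lesssim|\sigma|\qquad\text{for all cracks }K[b,s]\subset L\subset K[t_0-,s].
\end{equation}
So $P_L\sigma$ is $O(|\sigma|)$ in $H^2(7B)$. By \eqref{eq_compare} and Lemma \ref{lem_release}, for $t\le t'$,
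\begin{equation}\label{eq_near2}
\|(P_{K[t,s]}-P_{K[t',s]})\sigma\|^2\lesssim|\sigma|^2(m(t')-m(t)).
\end{equation}

\smallskip
\emph{Step 2. The function $V$.}
The embedding of $H^2(8B)$ into $L^2(8B)$ is Hilbert--Schmidt. Therefore the sum $V_1(s)=\sum_j|\sigma_j|^2$, taken over an orthonormal basis of the range of $\Pi_b-\Pi_s$, is a bounded nondecreasing function. For $s\le s'$, let $Z_{s,s'}$ be the range of $\Pi_s-\Pi_{s'}$. Then $Z_{s,s'}\subset\mathcal S$ and
\begin{equation}\label{eq_HS}
|z|^2\le(V_1(s')-V_1(s))\|z\|^2\qquad\text{for }z\in Z_{s,s'}.
\end{equation}
Let $y(s)=\Pi_sf(s)\in\mathcal S$. For any partition $(s_i)$, \eqref{eq_HS} and the Cauchy--Schwarz inequality give
\[
\sum_i|y(s_{i+1})-y(s_i)|\lesssim\int_0^T\|\dot f\|+(\sup V_1)^{1/2}\Big(\sum_i\|(\Pi_{s_i}-\Pi_{s_{i+1}})f(s_i)\|^2\Big)^{1/2}.
\]
The last sum is bounded, by the summation by parts used for \eqref{eq_riemann}. So $y$ has bounded variation for the seminorm $|\cdot|$. We define $V(s)$ as the sum of $V_1(s)$ and of the variation of $y$ on $[b,s]$. We will take $b_1$ such that $V(t_0-)-V(b_1)$ is small.

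\smallskip
\emph{Step 3. The far growth acts as a load.}
We claim that for $b_1\le s\le s'$ and every $t$, there is $\sigma\in y(s')+Z_{s,s'}$ such that
\begin{equation}\label{eq_claim}
P_{K[t,s]}\sigma=P_{K[t,s']}f(s'),\qquad|\sigma-y(s)|\lesssim V(s')-V(s).
\end{equation}
Write $P=P_{K[t,s]}$ and $Z=Z_{s,s'}$. Splitting an Airy function by a cut-off between $2B$ and $3B$ shows that
\[
H_{K[t,s']}=H_{K[t,s]}\cap H_{K[b,s']}=H_{K[t,s]}\cap Z^\perp.
\]
By \eqref{eq_near1} and \eqref{eq_HS}, we have $\|Pz\|^2\ge\frac12\|z\|^2$ on $Z$. So $z\mapsto\|P(y(s')+z)\|^2$ has a minimizer $z\in Z$, and we set $\sigma=y(s')+z$. Then $P\sigma$ is orthogonal to $Z$, whence $P\sigma=P_{K[t,s']}\sigma=P_{K[t,s']}f(s')$. Since $y(s')$ is orthogonal to $z$,
\[
\tfrac12\|z\|^2\le\|Pz\|^2=-\langle Py(s'),z\rangle=\langle y(s')-Py(s'),z-Pz\rangle\lesssim|z| .
\]
With \eqref{eq_HS}, this gives $|z|\lesssim V_1(s')-V_1(s)$ and proves the claim. Item i) follows from \eqref{eq_claim} and Step 1, applied to $\sigma-y(s)$.

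For any other time $t'$, we still have $P_{K[t',s']}f(s')=P_{K[t',s']}\sigma$, whose norm is at most $\|P_{K[t',s]}\sigma\|$. Hence, for $t'\le t$,
\begin{equation}\label{eq_mixed}
\begin{aligned}
\|(P_{K[t',s']}&-P_{K[t,s']})f(s')\|^2\le\|(P_{K[t',s]}-P_{K[t,s]})\sigma\|^2\\
&\le\|(P_{K[t',s]}-P_{K[t,s]})f(s)\|^2+C(V(s')-V(s))(m(t)-m(t')),
\end{aligned}
\end{equation}
where we used \eqref{eq_near2} for $y(s)$ and for $\sigma-y(s)$.

\smallskip
\emph{Step 4. The local energy balance.}
Let $(t_i)$ be a partition of $[s',s'']$. We go from $K(t_i)$ to $K(t_{i+1})$ through $K[t_i,t_{i+1}]$. By stability, the first of these two extensions releases at most its length under the load $f(t_i)$. Thus \eqref{eq_riemann} implies
\[
m(s'')-m(s')\le\liminf\sum_i\|(P_{K[t_i,t_{i+1}]}-P_{K[t_{i+1},t_{i+1}]})f(t_i)\|^2
\]
as the mesh tends to zero. By \eqref{eq_near2} and the uniform continuity of $f$, we can replace $f(t_i)$ by $f(t_{i+1})$ in this sum. We then apply \eqref{eq_mixed} to each term. The resulting sum telescopes and gives ii).
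\end{proof}

\subsection{Control of the minimality defect}

We increase $b_1$ so that $C_R(V(t_0-)-V(b_1))\le1/4$. Below, $t^*$ denotes either a time $t<t_0$ or a left limit $t-$ with $t\le t_0$.

\begin{lemma}\label{lem_remaining}
Let $x\in B$ be a sharp point of $K(t^*)$. Let $s\ge b_1$ be a time not later than $t^*$ such that $K(s)$ meets $\overline B(x,\rho)$, where $0<\rho\le R$. Then $m(t^*)-m(s)\lesssim\rho$.
\end{lemma}

\begin{proof}
Let $S=\partial B(x,2\rho)$ and $L_0=K(s)\cup S$. By Lemma \ref{lem_local} ii) with $s'=s$,
\begin{align*}
\tfrac34(m(t^*)-m(s))&\le\|(P_{K(s)}-P_{K[t^*,s]})f(s)\|^2\\
&\le\|(P_{K(s)}-P_{L_0})f(s)\|^2+\|(P_{L_0}-P_{K[t^*,s]\cup S})f(s)\|^2.
\end{align*}
The first term is $O(\rho)$ by Lemma \ref{lem_surgery} i) and \eqref{eq_bound}.

We estimate the second one by Lemma \ref{lem_release}. Let $L$ be an intermediate crack and let $z\in L\setminus L_0$. The Airy function of $(f(s),L)$ vanishes inside $S$, so $\Theta(z)=0$ if $z\in B(x,2\rho)$. Otherwise $d=|z-x|$ belongs to $(2\rho,2R]$. The set $K(s)$ contains an arc in $\overline B(x,2d)$ from $\overline B(x,d/2)$ to $\partial B(x,2d)$. This arc and $z$ belong to $K(t^*)$, and $x$ is sharp. Lemma \ref{lem_arms} ii) thus gives $\Theta(z)\le1/4$. So the second term is at most $\frac14(m(t^*)-m(s))$.
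\end{proof}

\begin{proposition}\label{prop_adapted}
Let $\delta>0$. If $b_1$ is close enough to $t_0$, the following holds. Let $x\in B$ be a tip created at a time $t>b_1$, with $K^x=K(t^*)$, and assume that $x$ is a sharp point of $K^x$. Let $w$ be the Airy function of $(f(t),K^x)$. Then $(w,K^x)$ is $\delta$-adapted at $(x,r_0,R)$ for all $r_0\le\min(R,\dist(x,K(b_1)))$.
\end{proposition}

\begin{proof}
Let $r_n=q^nr_0$. We introduce the entrance times
\[
s_n=\inf\{s:\ K(s)\cap B(x,r_n)\ne\emptyset\}\ge b_1 .
\]
The set $K(s_n-)$ does not meet $B(x,r_n)$, while $K(s_n)$ meets $\overline B(x,r_n)$. If $x$ is of the first kind, then $s_n<t$ and $s_n\to t$. If $x$ is of the second kind, then $s_n=t$ for large $n$. We define
\[
f_n=f(s_n),\qquad K_n=K[t^*,s_n].
\]
These cracks agree with $K^x$ in $B(x,R)$ and increase to $K^x$, so $w_n\to w$. By Lemma \ref{lem_local} i), we have $d_n\le C_R'(V(s_{n+1})-V(s_n))$.

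By Lemma \ref{lem_remaining}, $m(s_{j+1})-m(s_j)\lesssim r_j$. We apply Lemma \ref{lem_local} ii) to the triple $(s_n,s_j,s_{j+1})$ and sum over $j\ge n$. This gives
\[
\EE(f_n,K_n)\le\EE(f_n,K(s_n))+h_nr_n,\qquad h_n=C_R'\sum_{j\ge n}q^{j-n}(V(s_{j+1})-V(s_n)).
\]
A crack which agrees with $K_n$ outside $B(x,r_n)$ contains $K(s_n-)$. By \eqref{eq_step}, its energy is at least $\EE(f_n,K(s_n))$. So $(f_n,K_n)$ is $h_n$-minimal in $B(x,r_n)$. Finally,
\[
\sum_n(h_n+d_n)\le C_R''\sum_j(V(s_{j+1})-V(s_j))\le C_R''(V(t_0-)-V(b_1)),
\]
which tends to zero as $b_1\to t_0$.
\end{proof}

\begin{corollary}\label{cor_active}
The active point $x_0$ is a tip of the first kind created at time $t_0$, and $\Theta(x_0)=1$ for the pair $(f(t_0),K(t_0-))$.
\end{corollary}

\begin{proof}
If $x_0\in K(s)$ for some $s\in[b_1,t_0)$, Lemma \ref{lem_remaining} with $\rho\to0$ gives $m(t_0-)=m(s)$. This is impossible for an active point, so $x_0$ is a tip of the first kind. We apply Proposition \ref{prop_adapted} to $x_0$, with $\delta\to0$ and $r_0\to0$. The first pairs of the corresponding families satisfy the assumptions of Corollary \ref{cor_critical}, by \eqref{eq_compare}.
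\end{proof}

\section{Structure of the path and conclusion}

\begin{proof}[Proof of Theorem \ref{thm_tips} i)]
Let $x$ be a tip of the first kind. By Corollary \ref{cor_active} and Proposition \ref{prop_adapted}, Proposition \ref{prop_tip} applies if we take $R$ and then $r_0$ small enough.

Let $x$ be a tip of the second kind. Then $(f(t),K(t))$ is stable, and it is $0$-minimal in the small balls around $x$. Proposition \ref{prop_jump} and Corollary \ref{cor_critical} give $\Theta(x)=1$. So Proposition \ref{prop_tip} applies with a constant family.

In both cases, the energy release rate of the limit is $1$ by \eqref{eq_irwin}.
\end{proof}

For a tip $x$, we denote by $\ee_x$ the direction that we have just found.

\begin{proposition}\label{prop_path}
Let $x_0$ be active at $t_0-$ and let $\bar\eps\in(0,1/20)$. There are $t_1<t_0$ and a disc $B$ centred at $x_0$ such that
\[
N=B\cap K(t_0-)\setminus K(t_1)
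\]
is an arc ending at $x_0$, deprived of its initial point. Its points are created in monotone order, and $z'-z\in\VV(\ee_{x_0},\bar\eps)$ whenever $z$ precedes $z'$ on $N$. Moreover, $K(t_0-)$ is regular at every point of $N\setminus\{x_0\}$.
\end{proposition}

\begin{proof}
Let $\ee=\ee_{x_0}$, and let $\eps>0$ be much smaller than $\bar\eps$.

\smallskip
\emph{Step 1. A common cone for all the tips.}
Let $\delta$ be small enough for Proposition \ref{prop_tip} with the parameter $\eps$, and for Lemma \ref{lem_rigid} with the parameter $\eps_1$. By Corollary \ref{cor_active}, we can choose $R$ as in Section \ref{sec_local} such that $\Theta(x_0,4R/\delta)<1+\delta$. We take $B=B(x_0,R)$. We choose $b_1$ as in Proposition \ref{prop_adapted} and such that
\[
0<r_0:=\tfrac12\dist(x_0,K(b_1))\le\delta R.
\]
If $t_2>b_1$ is close enough to $t_0$, then $K(t_2)$ meets $B(x_0,\eps r_0)$ and $B\cap K(t_0-)\setminus K(t_2)$ is contained in this ball.

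Consider a tip $x\in B$ created at a time $t\in(t_2,t_0)$, or the tip $x_0$ itself. Increasing $t_2$ if necessary, we have by continuity
\[
1\le\Theta(x)\le\Theta(x,4R/\delta)\le1+\delta
\]
for the pair $(f(t),K^x)$; the lower bound comes from Propositions \ref{prop_active} and \ref{prop_jump}. So $x$ is sharp by Lemma \ref{lem_rigid}. Propositions \ref{prop_adapted} and \ref{prop_tip} give $K^x\cap B(x,r_0)\subset x-\VV(\ee_x,\eps)$.

Let $B'=B(x_0,r_0/2)$. A point of $K(t_2)\cap\partial B'$ belongs to the cones of both $x$ and $x_0$, so $|\ee_x-\ee|\lesssim\eps$. Hence all these tips satisfy
\begin{equation}\label{eq_cone}
K^x\cap B'\subset x-\VV,\qquad\VV:=\VV(\ee,C\eps).
\end{equation}

\smallskip
\emph{Step 2. Each jump is a single arc.}
Let $t\in(t_2,t_0)$ be such that $J=B\cap K(t)\setminus K(t-)$ is not empty. As $K(t)\setminus J$ is a crack, $J$ contains a tip $x$ of the second kind. Let $\Gamma$ be an arc of $K(t)$ issued from $x$ and stopped at its first contact $y$ with $K(t-)$. Let $L_0=(K(t)\setminus J)\cup\Gamma$.

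The crack $L_0$ joins $x$ to $\partial B'$. By \eqref{eq_cone} and Lemma \ref{lem_arms} ii), every crack $L$ between $L_0$ and $K(t)$ satisfies $\Theta\le C\eps^\kappa<1$ on $L\setminus L_0$. Lemma \ref{lem_release} and \eqref{eq_step} then show that $L_0=K(t)$. Thus $J=\Gamma\setminus\{y\}$.

We orient $\Gamma$ from $y$ to $x$. Let $z\in\Gamma\setminus\{x\}$, $d=|z-x|$ and $r=\sqrt\eps\,d$. Lemma \ref{lem_arms} ii) gives $\omega(z,r)\lesssim\eps^{\kappa/2}$. So Lemma \ref{lem_arc} applies to the subarc from $z$ to $x$, and $\Gamma\setminus\{x\}$ is of class $C^1$. By \eqref{eq_cone}, the chord of the subarc of length $r/2$ issued from $z$ has a component of size $O(\eps d)$ across $\ee$. Hence the tangent at $z$ is within $\eps':=C\eps^{\kappa/4}$ of $\pm\ee$. The sign is constant by continuity, and it is positive because $x-y\in\VV$.

As $z\to x$, we can repeat this argument with $\ee_x$ in place of $\ee$ and with $\eps\to0$, by Proposition \ref{prop_tip}. So $\Gamma$ is of class $C^1$ up to $x$.

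\smallskip
\emph{Step 3. Each jump starts at the previous tip.}
By Corollary \ref{cor_active}, we can choose $t_1\in(t_2,t_0)$ at which a tip is created in $B$. We only consider the tips created in $B$ from time $t_1$ on. By \eqref{eq_cone}, $x'-x\in\VV$ whenever $K^x\subset K^{x'}$. By Step 2, for $t_1\le s<t_0$, each point of $K(s)\cap B'$ belongs to $K^x$ for some tip $x$ created during $[t_1,s]$. In particular, there is a tip $x_1$ with
\[
x_1\in K(t_1),\qquad K(t_1)\cap B'\subset x_1-\VV .
\]
For $t\in(t_1,t_0)$, let $x^-$ be the limit of the tips created during $[t_1,t)$ as their abscissa $x\cdot\ee$ increases to its supremum. Then
\[
x^-\in K(t-),\qquad K(t-)\cap B'\subset x^--\VV .
\]

We claim that if there is a jump in $B$ at time $t$, its arc $\Gamma$ starts at $y=x^-$. Suppose that $a=|x^--y|>0$. Both $x^--y$ and $x-x^-$ belong to $\VV$. So there is $z\in\Gamma$ whose abscissa is the mean of those of $y$ and $x^-$. The crack $K(t-)$ joins $x^-$ to $\partial B'$ inside $x^--\VV$. It therefore contains a point $z'$ with the same abscissa as $z$, and $|z-z'|\lesssim\eps'a$.

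The arc $\Gamma$ crosses $\partial B(z,\rho)$ on both sides of $z$ for all $\rho\le a/4$. With $l=\sqrt{\eps'}\,a$, Lemma \ref{lem_arms} i) gives $\omega(z,2l)\lesssim(\eps')^{\kappa/2}$. We remove from $\Gamma$ the open subarc of length $l$ which ends at $z$, and we add $[z,z']$. The result is a crack containing $K(t-)$. By \eqref{eq_step} and \eqref{eq_surgery},
\[
l\lesssim\sqrt{\eps'}\,l+(\eps')^{\kappa/2}l,
\]
which is false for small $\eps$. The claim is proved.

\smallskip
\emph{Step 4. Conclusion.}
We order the points of $N\cup\{x_1\}$ by their time of creation, and along $\Gamma$ within a jump. Each point of $N$ is a tip of the first kind or lies on the arc of a jump. By \eqref{eq_cone}, Steps 2 and 3 and the convexity of the cones, $z'-z\in\VV(\ee,\bar\eps)$ whenever $z$ precedes $z'$. So $N$ is a Lipschitz graph over a subset of the interval $(x_1\cdot\ee,\,x_0\cdot\ee]$.

Consider an arc of $K(t_0-)$ issued from $x_0$ and stopped at its first contact with $K(t_1)$. It runs in $N$ and ends in $x_1-\VV$. So its projection covers the whole interval, and $N$ is an arc.

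It remains to check that the graph has a left derivative which is left-continuous. At a point of a jump, this follows from Step 2. At a tip $x$ of the first kind created at time $t$, we apply what we have just proved to $(x,t)$, with $\bar\eps$ arbitrarily small. It shows that the directions of the chords of $N$ tend to $\ee_x$ when their endpoints tend to $x$ from the left.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_tips} ii)]
By Proposition \ref{prop_active}, only finitely many points of $Q$ are active at $t-$. We apply Proposition \ref{prop_path} to each of them. Every other point of $Q$ has a neighborhood which does not meet $K(t-)\setminus K(s)$ for some $s<t$. We conclude by compactness.
\end{proof}

Our last task is to show that the later growth does not destroy the regularity.

\begin{lemma}\label{lem_persist}
Let $K_*$ be one of the cracks $K(t)$ or $K(t-)$. With countably many exceptions, each point of $\Omega$ where $K_*$ is regular has a neighborhood in which $K(T)=K_*$.
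\end{lemma}

\begin{proof}
Let $K_*$ be regular at $x\in\Omega$. There is $r>0$ such that, for $z$ near $x$ and $10|z-x|\le\rho\le r$, the set $K_*\cap\partial B(z,\rho)$ has diameter at least $\rho/2$. By Lemma \ref{lem_arms} i) and \eqref{eq_bound}, there is a small disc $B$ centred at $x$ such that
\[
\Theta_{P_Lf(s)}\le\tfrac12\quad\text{on }L\cap B
\]
for all cracks $L\supset K_*$ and all $s$. We choose $B$ so that $K(T)\cap\partial B$ is finite.

By Proposition \ref{prop_active}, the set $B\cap K(T)\setminus K_*$ contains no tip of the first kind. It is therefore covered by the later jumps. We apply Lemma \ref{lem_tree} to each of them. As the jumps are disjoint, this set is covered by at most $\#(K(T)\cap\partial B)$ arcs, which meet $K_*$ only at their endpoints. Every point of $K_*\cap B$ other than these endpoints has the required property. We conclude by covering the regular points of $K_*$ with countably many such discs.
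\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_main}]
Let $\Sigma$ be the set of points of $\Omega\cap K(T)\setminus K(0-)$ where $K(T)$ is not regular. It is relatively closed in $\Omega\setminus K(0-)$. We show that $\Sigma\cap Q$ is countable for each compact set $Q\subset\Omega$.

By Propositions \ref{prop_active} and \ref{prop_path}, for each $t\in(0,T]$ there is $s(t)<t$ such that $K(t-)$ is regular at all but finitely many points of $Q\cap K(t-)\setminus K(s(t))$. By Lemma \ref{lem_persist}, this set contains only countably many points of $\Sigma$.

The union $O$ of the open intervals $(s(t),t)$ is also the union of countably many of them. The set $(0,T]\setminus O$ is countable, since the intervals $(s(t),t)$ with $t\notin O$ are pairwise disjoint. So countably many of the intervals $(s(t),t]$ cover $(0,T]$. It follows that $\Sigma\cap Q$ contains only countably many tips of the first kind.

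Every other point of $\Sigma$ belongs to a jump. There are countably many jumps, and each of them contains only countably many points of $\Sigma$, by Proposition \ref{prop_jump} and Lemma \ref{lem_persist}.
\end{proof}

\end{document}
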